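\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\title[Sine kernel statistics on expanders of bounded degree]
{Sine kernel statistics for random phases on expander graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\EE}{{\bf E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Yy}{{\mathcal Y}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bM}{{\bf M}}

\begin{document}

\begin{abstract}
Independent uniform phases are placed on the edges of a $d$-regular expander with $n$ vertices and logarithmic girth, where $d\ge3$ is fixed. It is shown that the resulting matrix has the local eigenvalue statistics of the Gaussian unitary ensemble at every bulk energy. Its density of states follows the Kesten--McKay law down to the scale $n^{-1+\varepsilon}$, and its bulk eigenvectors are completely delocalized. No average over the graph is taken, so the result applies to explicit Ramanujan graphs.
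\end{abstract}

\maketitle

\section{The Result}

The eigenvalues $E_1,\ldots,E_n$ of a large complex Hermitian matrix with independent entries obey two universal laws. On the scale of the whole spectrum, their density is Wigner's semicircle. On the scale of their spacing, they are correlated as in the Gaussian unitary ensemble (GUE). This means that, at an energy $E$ where the density of states $\rho$ is positive, the points $x_i=n\rho(E)(E_i-E)$ satisfy
\begin{equation}\label{eq-sine}
\lim_{n\to\infty}\EE\!\!\sum_{i_1,\ldots,i_k\text{ distinct}}\!\!O(x_{i_1},\ldots,x_{i_k})
=\int O(x)\det\Bigl[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Bigr]_{i,j=1}^k dx
\end{equation}
for all $k$ and all $O\in C_c(\mathbb R^k)$.

Schenker and Schulz-Baldes \cite{SS} asked how much independence random matrix behavior requires, and showed that the first law survives strong correlations. Their motivation was the Anderson model, which has a bounded number of random variables per row, placed on a fixed graph. Here we prove the second law for an operator with these two features.

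The closest earlier results need either more randomness or a random graph. For correlated entries, universality is proved in \cite{AEK,EKS} when the covariance dominates that of a full Gaussian ensemble. Sparse Erd\H os--R\'enyi graphs of degree $n^\varepsilon$ are treated in \cite{HLY}. For random regular graphs of fixed degree, the local law goes back to \cite{BHY}. Bulk universality for these graphs was obtained recently \cite{O1,HHW}, also with weak diagonal disorder \cite{O2}. On a given regular graph of large girth, delocalization and quantum ergodicity are known with logarithmic rates \cite{BL,AL}, and random signs have been studied through the global spectrum and its edge \cite{So,MOP}. For regular graphs with magnetic phases, GUE statistics were predicted in \cite{OS}. To our knowledge, \eqref{eq-sine} has not been proved before for independent disorder on a deterministic sequence of graphs of bounded degree.

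The set-up is as follows. Fix $d=q+1\ge3$. Along a sequence $n\to\infty$, suppose given a $d$-regular graph on $n$ vertices such that, for some constant $\gamma>0$,
\begin{align}
\tag{C1}&\text{every cycle has length at least }\gamma\log n,\\
\tag{C2}&\text{all adjacency eigenvalues but one lie in }[-d+\gamma,d-\gamma].
\end{align}
Let $H_{xy}=e^{i\varphi_{xy}}$ if $x\sim y$ are neighbors, and $H_{xy}=0$ otherwise. The phases $\varphi_{xy}=-\varphi_{yx}$ are uniformly distributed and independent for distinct edges. For $\im z>0$, define $u$ and $m(z)$ by
$$
z=u^{-1}+qu,\qquad |u|<q^{-1/2},\qquad m(z)=-\frac{u}{1-u^2}.
$$
Then $m$ is the Stieltjes transform of the Kesten--McKay density
$$\rho(E)=\frac{d\sqrt{4q-E^2}}{2\pi(d^2-E^2)}.$$

\begin{theo}\label{theo1}
Assume {\rm (C1)} and {\rm (C2)}, and let $I\subset(-2\sqrt q,2\sqrt q)$ be a compact interval.

{\rm (i)} For all $b,D>0$ there is $c>0$ such that, for large $n$ and with probability at least $1-n^{-D}$,
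$$
\bigl|\tfrac1n\Tr(H-z)^{-1}-m(z)\bigr|\le n^{-c}\qquad\text{whenever }\re z\in I,\ \im z\ge n^{-1+b}.
$$

{\rm (ii)} The eigenvalues of $H$ satisfy \eqref{eq-sine} at every $E\in I$.
\end{theo}

\noindent\emph{Remark:} The disorder is not weak, and there is no average over $E$. By (C1) the phases can be gauged away on large balls, which provides the small parameter. The need for (C2) is illustrated in Section~\ref{examples}. The proof uses that the phases are continuous variables, and it does not cover random signs.

Our proof is an induction on the spectral scale. Adding independent Gaussians of variance $\eta$ to the phases does not change the law of $H$. We compress this perturbation to a spectral window of width $\eta$ and follow its covariance as $\eta$ decreases. In a window of $n^b$ levels it has become that of a GUE, and a theorem on Dyson Brownian motion \cite{LSY} applies. The use of stochastic characteristics comes from \cite{SW,YY}. Bounding crossing terms by a covariance norm is the idea of \cite{BBH}, and the final comparison is in the spirit of \cite{XYYY}.

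\subsection*{Proof of Theorem \ref{theo1}}

We write $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for the operator norm. The relation $\xi\prec\zeta$ means that, for all $\varepsilon,D'>0$ and large $n$, one has $\xi\le n^\varepsilon\zeta$ with probability at least $1-n^{-D'}$. For Hermitian matrices it refers to the operator order. All our random variables have polynomially bounded moments, so deterministic bounds in the sense of $\prec$ pass to expectations. Resolvent bounds become simultaneous in the spectral parameter by using a net.

Two standard inequalities are used throughout. If $g,g'$ are independent standard Gaussian vectors and $F$ takes values in a normed space, then each $L^k$ norm of $F(g)-\EE F$ is at most $\pi/2$ times that of the derivative of $F$ at $g$ in the direction $g'$ (Maurey--Pisier \cite{P1}). For matrices of size at most $n^2$ and fixed $p\in[2,\infty]$, the noncommutative Khintchine inequality \cite{P2} gives
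$$
\Bigl\|\sum g_eF_e\Bigr\|_p^2\prec\Bigl\|\sum F_eF_e^*\Bigr\|_{p/2}+\Bigl\|\sum F_e^*F_e\Bigr\|_{p/2}.
$$

For an edge $e$ let $A_e=\partial H/\partial\varphi_e$, and put $\Ss(F)=\sum_eA_eFA_e$. The nonzero entries of $\Ss(F)$ are
\begin{equation}\label{eq-S}
\Ss(F)_{xx}=\sum_{y\sim x}F_{yy},\qquad \Ss(F)_{xy}=-H_{xy}^2F_{yx}\quad(x\sim y).
\end{equation}
Let $r=\lfloor\frac\gamma{10}\log n\rfloor$ and $\psi=q^{-r/10}$. If $x,y$ have distance at most $r$, let $\Tt_{xy}$ be the product of the entries of $uH$ along the geodesic from $x$ to $y$. Otherwise let $\Tt_{xy}=0$. Thus $m\Tt$ is the truncated Green function of the tree, and $\Ss(\Tt)=d-uH$.

\begin{lemma}\label{lem1}
For every $D$ there is $c_0>0$ such that, with probability at least $1-n^{-D}$,
$$|(H-z)^{-1}_{xy}-m(z)\Tt_{xy}|\le2\psi|m(z)|$$
for all $x,y$ and all $z$ with $\re z\in I$ and $\im z\ge n^{-c_0}$.
\end{lemma}

\begin{proof}
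Put $\Gg=m^{-1}(H-z)^{-1}=(1-u^2)(1+qu^2-uH)^{-1}$ and $\Ee=\Gg-\Tt$. For small $u$, $\Gg$ is the sum over all non-backtracking paths, which settles the case $\im z\ge n$.

Let the phases perform independent stationary Brownian motions for $t\le0$, and replace $u$ by $e^{t/2}u$. The entries of $uH$ are then martingales, independent for distinct edges, so $\Tt$ is a martingale. We have $\partial_e\Gg=-m\Gg A_e\Gg$. At fixed $uH$, the time derivative of $\Gg^{-1}$ is $m^2(d-uH)=m^2\Ss(\Tt)$. It\^o's formula therefore gives
$$
d\Ee=m^2\Gg\Ss(\Ee)\Gg\,dt-\sum_e\bigl(m\Gg A_e\Ee+m\Ee A_e\Tt+\Theta_e\bigr)d\varphi_e,
$$
where $\Theta_e=m\Tt A_e\Tt+\partial_e\Tt$.

Let $\sigma=1-\sqrt q|u|$. The argument of $u$ is constant in time and bounded away from $0$ and $\pi$, so $|m|\im z$ is comparable to $\sigma$. Also $\sum_y|\Tt_{xy}|^2\le C/\sigma$. If $x$, $y$ and the endpoints of $e$ are mutually within distance $r$, then $(\Theta_e)_{xy}=0$ by the resolvent identity on the tree. Otherwise $\partial_e\Tt_{xy}=0$, and each term of $(\Tt A_e\Tt)_{xy}$ has a factor spanning a distance of at least $r/2$. Hence
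$$\sum_e|(\Theta_e)_{xy}|^2\le C|m|^2\sigma^{-1}q^{-r/2}.$$

Fix an even $k\ge6$. Let $X=\sum_{x,y}|\Ee_{xy}|^k$, which tends to $0$ as $t\to-\infty$, and stop when $X=1$. Until then $\|\Gg\|_{\ell^{k'}\to\ell^k}\le C$, where $k'$ is the dual exponent. Indeed, the rows and columns of $\Tt$ are bounded in $\ell^{k/2}$, so Young's inequality applies. The identity $\Gg\Gg^*=\Gg^*\Gg=\im(m\Gg)/(|m|^2\im z)$ now bounds the $\ell^2\to\ell^k$ norms of $\Gg$ and $\Gg^*$ by $C\sigma^{-1/2}$. It also bounds the row and column sums of $|\Gg_{xy}|^2$ by $C/\sigma$.

Let $\epsilon_y$ be the largest $|\Ee_{ab}|$ with $a,b$ within distance one of $y$. The $\ell^k$ norm of row $x$ of $\Gg\Ss(\Ee)\Gg$ is at most $C\sigma^{-1/2}(\sum_y|\Gg_{xy}|^2\epsilon_y^2)^{1/2}$. By the Schur test on $\ell^{k/2}$, the $\ell^k$ norm of all entries together is at most $C\sigma^{-1}X^{1/k}$. The same test bounds the $\ell^{k/2}$ norm of the array
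$$\sum_e|(\Gg A_e\Ee+\Ee A_e\Tt)_{xy}|^2$$
by $C\sigma^{-1}X^{2/k}$. By H\"older's inequality, the drift of $X$ is thus at most
$$C_k|m|^2\sigma^{-1}\bigl(X+n^2q^{-rk/4}\bigr).$$
The time integral of $|m|^2/\sigma$ is at most $C+C\log(1/\sigma)$. Gronwall's lemma gives $\EE X\le C_k\sigma^{-C_k}n^2q^{-rk/4}$ for the stopped process at $t=0$. Apply Markov's inequality at the level $\psi^k$, choosing first $k$ large and then $c_0$ small.
\end{proof}

We use Lemma \ref{lem1} on a slightly larger interval than $I$. Fix $E\in I$; all estimates are uniform in $E$. From now on $m$ without argument means $m(E+i0)$, and
$$\beta=E/d,\qquad\kappa=d-\beta E>0.$$
Since $d\,u\,m(z)=1+zm(z)$, we have
\begin{equation}\label{eq-self}
\Ss(m(z)\Tt)=\kappa m-\beta-u\,m(z)(H-E)+O(|z-E|).
\end{equation}

The window of width $\eta$ is described by the weight $K=|H-E-i\eta|^{-1}$. Put
\begin{gather*}
N=n\eta,\qquad J=\eta K,\qquad\langle F\rangle=N^{-1}\Tr JF,\\
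M(w)=K^{-1/2}(H-w)^{-1}K^{-1/2},\qquad B_e=\sqrt\eta\,K^{1/2}A_eK^{1/2}.
\end{gather*}
Then $\langle M(w)\rangle=\frac1n\Tr(H-w)^{-1}$, and $\|M(w)\|$ is bounded on
$$\Dd(\eta)=\{w:\ \eta/C\le\im w\le C\sqrt\eta,\ |w-E|\le C\im w\}.$$
Statements about $\Dd(\eta)$ are meant for every fixed $C$.

Let $g_e$ be independent standard Gaussians, and let $W$ be an independent GUE matrix with entries of variance $1/n$. We shall compare
$$Y=\sum_eg_eB_e\qquad\text{and}\qquad Z=\sqrt{\kappa\eta}\,K^{1/2}WK^{1/2}.$$
Expectations are now taken at fixed $H$. Identify $\mathbb C^n\otimes\mathbb C^n$ with the $n\times n$ matrices by $(A\otimes B)F=AFB^T$. The tensor $\EE\,Y_{ij}Y_{kl}$ has two ``plain'' legs $i,k$ and two ``conjugate'' legs $j,l$. It can be arranged into a Hermitian operator in three ways:
$$
S_1=\EE\,Y\otimes Y,\qquad S_2=\EE\,Y\otimes\overline Y,\qquad S_3=\EE\,|Y\rangle\langle Y|.
$$
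In particular $S_2(F)=\EE\,YFY$. For the corresponding operators of $Z$ one has $S_2^0(F)=\kappa\langle F\rangle J$ and $\|S_1^0\|,\|S_3^0\|\le\kappa/N$. Let $R$ be the difference of the two tensors, with arrangements $R_a=S_a-S_a^0$. We write $F^\natural$ for $F$ on a plain leg and for $\overline F$ on a conjugate leg.

Assume that $\max_xK_{xx}\prec1$. Then
\begin{equation}\label{eq-basic}
\EE Y^2+\EE Z^2\prec J,\qquad\Tr J\prec N,\qquad\|S_a\|+\|\Tr_1S_a^2\|+\|\Tr_1R_a^2\|\prec1,
\end{equation}
where $\Tr_1$ is the partial trace over either leg. The first bound follows from \eqref{eq-S}. It controls $S_1$ and $S_2$ by the Cauchy--Schwarz inequality. The Gram matrix $(\Tr B_eB_f)$ has the norm of $S_3$, and it is bounded by the Schur test because $\eta\sum_y|K_{xy}|^2\le K_{xx}$. Finally, $\Tr_1S_a^2$ equals $\sum_{e,f}\Tr(B_eB_f)B_eB_f$ or its transpose.

Let $H'$ have the phases $\varphi_e+\sqrt\eta g_e$. It has the same law as $H$, and
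\begin{equation}\label{eq-lin}
K^{1/2}(H'-H)K^{1/2}=Y-\tfrac E2J+V,\qquad\|V\|\prec\sqrt\eta.
\end{equation}
Indeed, the mean of the left side is $(e^{-\eta/2}-1)KH=-\frac E2J+O(\eta)$. The rest of $V$ is a sum of independent centered edge terms with coefficients $\prec\eta$, to which symmetrization and Khintchine's inequality apply.

\begin{lemma}\label{lem2}
Assume $\max K_{xx}\prec1$. Let $H^\sharp=H+K^{-1/2}\Yy K^{-1/2}$, where $\Yy$ is a combination of $Y,Z,J,V$ with bounded real coefficients and $\eta$ is a negative power of $n$. If $|z-E|\le C(\eta+|\im z|)$, then
$$K^{-1/2}|H^\sharp-z|^{-1}K^{-1/2}\prec1+\eta/|\im z|.$$
\end{lemma}

\begin{proof}
Let $y=n^\varepsilon\eta$, $K_y=|H-E-iy|^{-1}$ and $\Delta=K_yK^{-1}\le1$. Since $\Delta J\le n^{-\varepsilon}$, Khintchine's inequality and \eqref{eq-basic} give $\|\Delta^{1/2}\Yy\Delta^{1/2}\|\le\frac12$ with overwhelming probability. A Neumann series then shows, for all $y'\ge y$,
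$$\|K_y^{-1/2}(H^\sharp-E-iy')^{-1}K_y^{-1/2}\|\le2.$$
For $|x|\le n$ one has $|x-iy|^{-1}\le C\sum_{j\ge0}\im(x-i2^jy)^{-1}$, with $O(\log n)$ terms. Hence $|H^\sharp-E-iy|^{-1}\le CK\log n$. Passing from $E+iy$ to $z$ costs a factor $Cn^\varepsilon(1+\eta/|\im z|)$.
\end{proof}

Next we collect the tools for passing from $H$ at scale $\eta$ to $H'$ at scale $\eta'=\theta\eta$, where $\theta\ge\eta^{1/10}$. Primed quantities refer to the latter. In $\theta^{-C}$ the exponent is always an absolute constant. Put
$$
G(z)=\bigl(M(z)^{-1}+Y-\tfrac E2J\bigr)^{-1},\qquad L=1+\sum_{y=2^j\eta'\le\eta}\im G(E+iy),
$$
with $j\ge0$, and let $T=(K')^{1/2}K^{-1/2}$. By \eqref{eq-lin} and Lemma \ref{lem2}, for $z\in\Dd(\eta')$,
\begin{equation}\label{eq-T}
\|G(z)\|\prec\theta^{-1},\quad\|T^*M'(z)T-G(z)\|\prec\theta^{-2}\sqrt\eta,\quad T^*T\prec L\prec\theta^{-1}.
\end{equation}
We have $J'=\theta TJT^*$. The tensor $R'$ is obtained from $\theta(R+\tilde R)$ by applying $T^\natural$ to every leg, where $\tilde R$ accounts for the change from $A_e$ to $A_e'$. This change is supported on the edge $e$ and has norm $\prec\sqrt\eta$. The proof of \eqref{eq-basic} and the Cauchy--Schwarz inequality thus give
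\begin{equation}\label{eq-tilde}
\|\tilde R_a\|\prec\sqrt\eta,\qquad\|\tilde R_2(F)\|\prec\sqrt\eta\,\|F\|,\qquad\|\tilde R\|_2\prec\sqrt{\eta N}=N/\sqrt n.
\end{equation}

Given a number $s$, put $\omega=z+\eta(s+E/2)$ and $\Xi=S_2(G)-sJ$, so that $G=M(\omega)-M(\omega)(Y+sJ)G$. Let $G_j=G(z_j)$, with $z_j$ or $\overline{z_j}$ in $\Dd(\eta')$, and let $M_j=M(\omega_j)$. Gaussian integration by parts gives
\begin{multline}\label{eq-ibp}
\EE\,G_1\otimes G_2^\natural\otimes\cdots=\EE\,M_1(1+\Xi_1G_1)\otimes G_2^\natural\otimes\cdots\\
+\sum_{j\ge2}\EE\,\bigl[(M_1\otimes G_j^\natural)S_a(G_1\otimes G_j^\natural)\bigr]\otimes\bigotimes_{l\ne1,j}G_l^\natural.
\end{multline}
The bracket acts on the legs $1$ and $j$, with $a=1$ if leg $j$ is plain and $a=2$ otherwise.

There are two concentration bounds. Let $v^2$ be the supremum of $\sum_e|\langle f,B_ef'\rangle|^2$ over unit vectors $f,f'$. For at most four legs and fixed unit tensors $\Phi,\Psi$, the Maurey--Pisier inequality gives
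\begin{equation}\label{eq-conc}
|(1-\EE)\langle\Phi,G_1\otimes G_2^\natural\otimes\cdots\Psi\rangle|\prec\theta^{-C}v.
\end{equation}
This applies to the entries of $K^{1/2}GK^{1/2}$. Therefore $\langle G\rangle$ fluctuates by $\prec\theta^{-C}v$, and by \eqref{eq-S} so does $S_2(G)$ in operator norm.

Secondly, let $U\ge0$ be a fixed operator on two legs and $\Gamma=U(L\otimes L^\natural)U$. Then
\begin{equation}\label{eq-Gamma}
\|\Gamma-\EE\Gamma\|_p^2\prec\theta^{-C}\|U^2\|_p\,\sup_O\|(S_2\otimes{\rm id})(OU^2O^*)\|_p.
\end{equation}
Here $O$ runs over tensor products of two contractions, and the supremum includes the analogous expression on the second leg, which obeys the same estimates below. To see \eqref{eq-Gamma}, note that $\partial\Gamma/\partial g_e$ is a sum of $O(\log n)$ terms $UO(B_e\otimes1)OU$ and their mirror images, with $O$ a multiple of $G\otimes(L^\natural)^{1/2}$. Now apply the inequalities of Maurey--Pisier, Khintchine and H\"older.

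The induction starts from a spectral gap, and this is where (C2) enters. Fix $D$. Decrease $c_0$ so that $c_0\le\frac1{100}$ and $\eta_0=n^{-c_0/2}$ satisfies $\psi\le\eta_0^{10}$. At the scale $\eta=\eta_0$ only, we replace $K$ by the comparable weight
$$K=|H-w_0|^{-1},\qquad w_0=E+\eta(\kappa m-\beta+E/2).$$
All of the above bounds remain valid up to constants.

\begin{lemma}\label{lem3}
Let $\eta=\eta_0$ and $\hat J=J/\|J\|_2$. There is $c>0$ such that, with probability $1-O(n^{-D})$,
$$\|S_1\|\le1-c,\qquad S_2=|\hat J\rangle\langle\hat J|+S^\perp+O(\sqrt\eta),$$
where $S^\perp$ is Hermitian, $S^\perp\hat J=0$ and $\|S^\perp\|\le1-c$.
\end{lemma}

\begin{proof}
We first show that $\|H\|\le d-c$ outside an event of exponentially small probability. Suppose a unit eigenvector $f$ has an eigenvalue of modulus above $d-\varepsilon^2$. By (C2), $|f|$ is within $C\varepsilon$ of a constant vector. Hence, for all but $n/10$ edges, $\varphi_{xy}$ is within $C\sqrt\varepsilon$ of $\arg f_x-\arg f_y$ modulo $\pi$. A union bound over a net for these arguments gives probability at most $C^n\varepsilon^{(d/2-1-1/10)n/2}$, which is exponentially small for small $\varepsilon$. The matrix $(H_{xy}^2)$ has the law of $H$, so we may assume that its norm is at most $d-c$. We also assume the conclusion of Lemma \ref{lem1}.

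Put $V_e=\sqrt\eta KA_e$. As $\eta K^2=\im(H-w_0)^{-1}/(\kappa\im m)$, we have
$$\Omega:=\sum_eV_e^*V_e=\eta\Ss(K^2)=1-\tfrac\beta\kappa(H-E)+O(\eta).$$
Since $\|J\|_2^2$ is comparable to $N$ and $S_2(J)=J^{1/2}\Omega J^{1/2}$, it follows that $S_2\hat J=\hat J+O(\sqrt\eta)$.

Let $\chi$ be the spectral projection of $H$ on $[E-\sqrt\eta,E+\sqrt\eta]$. By \eqref{eq-basic} and Cauchy--Schwarz, compressing $S_1$ or $S_2$ by $\chi\otimes\chi^\natural$ changes it by $\prec\eta^{1/4}$. Let $X$ be an eigenvector of a compressed operator, with eigenvalue $\mu$ and $|\mu|\ge1-\varepsilon$. Let $\flat$ denote complex conjugation in the case of $S_1$, and do nothing in the case of $S_2$. Then $F=K^{1/2}X(K^\flat)^{-1/2}$ satisfies $F=\chi F\chi^\flat$ and $\chi\sum_eV_eFV_e^\flat\chi^\flat=\mu F$. Normalize $\|F\|_2=1$. Expanding the square gives
\begin{equation}\label{eq-defect}
\sum_e\|V_eF-\operatorname{sgn}(\mu)F(V_e^\flat)^*\|_2^2=2-2|\mu|+o(1)\le3\varepsilon.
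\end{equation}

Let $\varrho_x$ be row $x$ of $\sqrt\eta K^\flat$. Up to a gauge transformation, a factor $1/\kappa$ and an error $o(1)$, the inner product of two rows at distance $0,1,2$ is
$$1,\qquad E/d,\qquad(E^2-d)/(dq).$$
The resulting Gram matrix of $\varrho_x$ and its $d$ neighbors has rank $d$. Its kernel is the relation $\sum_{y\sim x}H^\flat_{xy}\varrho_y=E\varrho_x$. Since $d\ge3$, the rows $\varrho_x,\varrho_y,\varrho_{y'}$ are uniformly linearly independent for distinct neighbors $y,y'$ of $x$. The same holds for the columns of $\sqrt\eta K$.

For $e=\{x,y\}$, all rows of $F(V_e^\flat)^*$ lie in the span of $\varrho_x$ and $\varrho_y$. Hence the term $e$ of \eqref{eq-defect} controls the squared distance of row $x$ of $F$ from this span. Using two edges at each $x$, we find numbers $f_x$ with
$$\|F-\operatorname{diag}(f)\sqrt\eta K^\flat\|_2^2\le C\varepsilon.$$
In particular $\|f\|_2$ is of order one. Moreover $\|(H-E)F\|_2=o(1)$, so
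$$\sum_x\Bigl\|\sum_{y\sim x}H_{xy}f_y\varrho_y-Ef_x\varrho_x\Bigr\|^2\le C\varepsilon.$$
Put $h_{xy}=H_{xy}/H_{xy}^\flat$ for $x\sim y$, and $h_{xy}=0$ otherwise. The description of the kernel yields
$$
2\bigl(d^2\|f\|_2^2-\|hf\|_2^2\bigr)=\sum_x\sum_{y,y'\sim x}|h_{xy}f_y-h_{xy'}f_{y'}|^2\le C\varepsilon.
$$

For $S_1$ we have $h=(H_{xy}^2)$, and this is impossible for small $\varepsilon$. For $S_2$, $h$ is the adjacency matrix, so $f$ is close to a constant by (C2). In this case we may take $X=K^{1/2}PK^{1/2}$ with $P$ Hermitian. Then $F=KP$, and for a real number $t\ne0$
$$\|X-tK\|_2\le\|K(P-t)\|_2\le C\sqrt\varepsilon\,|t|\,\|K\|_2.$$
Two orthogonal eigenvectors cannot both have this property. So $S_2$ has at most one eigenvalue outside $[-1+c,1-c]$, and $\hat J$ approximates its eigenvector up to $O(\sqrt\eta)$.
\end{proof}

We can now formulate the induction. With a small absolute constant $c_1$, let
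$$\theta_0=\eta_0^{c_1},\qquad\eta_1=\theta_0\eta_0,\qquad\lambda=\theta_0^{1/8}.$$
Choose an even $p$ with $n^{2/p}\le\lambda^{1/10}$, and any $b>0$ so small that $N_*=n^b\le\lambda^{-1/3}$. We call the scale $\eta$ \emph{good} if, outside an event of probability $O(n^{-D})$ and for all $w\in\Dd(\eta)$,
\begin{align}
\tag{G1}&\max_xK_{xx}\prec1,\qquad|\langle M(w)\rangle-m|\prec N_*^{-1/4},\\
\tag{G2}&\|R_2(M(w))+\beta J\|_p\prec\lambda^{1/3},\\
\tag{G3}&\max_a\|R_a\|_p\prec\lambda^2\quad\text{if }N\ge\lambda^{-6},\\
\tag{G4}&\|R\|_2\prec N\lambda^7+\lambda.
\end{align}
When conditioning on $H$, a diagonal argument allows us to treat these as deterministic bounds with factors $n^{o(1)}$.

\begin{lemma}\label{lem4}
The scale $\eta_1$ is good.
\end{lemma}

\begin{proof}
Write $|H-w|^{-1}=\frac2\pi\int_0^\infty(|H-w|^2+t^2)^{-1}dt$. At both scales $\eta_0$ and $\eta_1$, Lemma \ref{lem1} then gives
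\begin{equation}\label{eq-Kxy}
|K_{xy}|\prec q^{-\operatorname{dist}(x,y)/2}+\psi.
\end{equation}
Together with \eqref{eq-self}, Lemma \ref{lem1} thus implies (G1) and (G2). By \eqref{eq-basic}, $\|S_3\|_2^2\le\|S_3\|\Tr S_3\prec N$, which implies (G4).

For (G3), take $\eta=\eta_0$ and $\theta=\theta_0$. It suffices to prove $\|R_a'\|\prec\theta^{1/2}=\lambda^4$. By \eqref{eq-T} and \eqref{eq-tilde}, we may ignore $\tilde R$.

The Schur test and \eqref{eq-Kxy} give
$$\Bigl\|\sum_{e,f}\Tr(B_eB_f)B_eB_f\Bigr\|\le C\eta\max_x\sum_y|K_{xy}|^3\prec\eta.$$
Diagonalize the Gram matrix and split its eigenvalues at $\nu=\sqrt\eta$. This writes $Y=Y_-+Y_+$ with independent terms, where $Y_-$ has covariance at most $\nu$ and $\EE Y_+^2\prec\nu$. In particular $v^2\prec\nu$.

Take $U=|S_a|^{1/2}$ and $p=\infty$ in \eqref{eq-Gamma}. The part $Y_+$ contributes $\prec\nu$ to the supremum. The completely positive map belonging to $Y_-$ is at most $F\mapsto\nu\,1\otimes\Tr_1F$. By the Kadison--Schwarz inequality and \eqref{eq-basic}, it contributes $\prec\nu^{1/2}$. For small $c_1$ we conclude that
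\begin{equation}\label{eq-Gamma0}
\|\Gamma-\EE\Gamma\|\prec\theta^{-C}\nu^{1/4}\le1.
\end{equation}

To compute $\EE\Gamma$, choose $s=\kappa m-\beta$, so that $\omega=w_0+iy$ for $z=E+iy$. Outside an event of probability $O(n^{-D})$ for $H$, the conclusion of Lemma \ref{lem1} holds for $H'$ with conditional probability at least $\frac12$. Combining this with \eqref{eq-self}, \eqref{eq-T} and \eqref{eq-conc} gives $\|\Xi\|\prec\theta^{-C}\nu^{1/2}$. By \eqref{eq-ibp}, $\EE G-M(\omega)$ obeys the same bound, and therefore $\|\EE L\|\prec1$.

Let $z_j=E\pm iy_j$ with $\eta'\le y_j\le\eta$. Put $\bG=\EE\,G_1\otimes G_2^\natural$ and $\bM=M_1\otimes M_2^\natural$, which is a contraction. For a fixed tensor $X$ and a fixed contraction $O$ on one leg,
$$\EE\|S_a(OY\otimes1)X\|^2\le\bigl(\nu\|\Tr_1S_a^2\|+\|S_a\|^2\|\EE Y_+^2\|\bigr)\|X\|^2\prec\nu\|X\|^2,$$
and likewise on the other leg. By the Maurey--Pisier inequality, $S_a(G_1\otimes G_2^\natural)X$ may thus be replaced by its mean in \eqref{eq-ibp}. For $a=1,2$ this gives
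$$\bG=\bM+\bM S_a\bG+O_\prec(\theta^{-C}\nu^{1/2}).$$

For $a=1$, Lemma \ref{lem3} shows $\|\bG\|\le C$. Let $a=2$, and first let $z_1,z_2$ lie in opposite half planes. By Lemma \ref{lem1} and Cauchy's estimate,
$$\langle\hat J,\bM\hat J\rangle=\Tr\bigl[(H-\omega_1)^{-1}(H-\overline{\omega_2})^{-1}\bigr]/\Tr K^2=o(1).$$
Lemma \ref{lem3} then gives $\|S_2\bM S_2\|\le1-c'$, and again $\|\bG\|\le C$.

If $z_1,z_2$ lie in the same half plane, put $y=\max(y_1,y_2)$. Then $\bM\hat J=\hat J+O(y/\eta)$. Moreover $\|\bG\|\prec\eta/y$. To see this, replace the resolvents by their absolute values using Cauchy--Schwarz, and bound one by Lemma \ref{lem2} and the other by $L$. With $P=1-|\hat J\rangle\langle\hat J|$, the equation for $\bG$ now yields $\|P\bG\|\le(1-c)\|P\bG\|+O_\prec(1)$. Summing over $z_1,z_2$, we obtain
$$\EE\,L\otimes L\prec1,\qquad\EE\,L\otimes\overline L\prec1+\theta^{-1}|\hat J\rangle\langle\hat J|.$$

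We have $S_a'=X\operatorname{sgn}(S_a)X^*$ with $X=\sqrt\theta(T\otimes T^\natural)U$, and $X^*X\prec\theta\Gamma$. By \eqref{eq-Gamma0}, $\|S_1'\|\prec\theta$ and
$$\|S_3'\|\prec\theta+\sum_e(\Tr B_e\hat J)^2\prec\theta+\psi^2,$$
where the last step uses Lemma \ref{lem1} and $\Tr A_e\Tt=0$. For $a=2$, the second singular value of $X$, and hence of $S_2'$, is $\prec\theta^{1/2}$. Lemma \ref{lem1} for $H'$ and \eqref{eq-self} show that $J'$ is an eigenvector of $S_2'$ with eigenvalue $\kappa\im m$, up to a relative error $O(\sqrt{\eta'})$. The same is true for the rank one operator $(S_2^0)'$. Thus $\|R_2'\|\prec\theta^{1/2}$.
\end{proof}

For the remaining steps let $\theta=n^{-\tau}$. We take $\tau>0$ so small that
$$\theta^{-C}\le\min(\lambda^{-1/(10p)},N_*^{1/10}),$$
and such that $\eta_*=N_*/n$ is one of the scales $\theta^j\eta_1$. The number of steps does not depend on $n$, so each may lose a factor $n^{o(1)}$.

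\begin{lemma}\label{lem5}
If $\eta\le\eta_1$ is good and $\theta\eta\ge\eta_*$, then $\theta\eta$ is good.
\end{lemma}

\begin{proof}
We verify the conditions for $H'$. The errors in \eqref{eq-T} and \eqref{eq-tilde} are negligible in each of them, since $\sqrt\eta\le\lambda^8$.

By (G3) and (G4), $\|R_a\|\prec\lambda$ for every $N$, and hence $v^2\prec\lambda+1/N$. As a map on matrices, $R_2\otimes{\rm id}$ has norm $\prec\lambda$ for $\|\cdot\|_2$. It has norm $\prec1$ for $\|\cdot\|$, by complete positivity of $S_2,S_2^0$ and \eqref{eq-basic}. Interpolation gives
\begin{equation}\label{eq-interp}
\|(R_2\otimes{\rm id})(F)\|_p\prec\lambda^{2/p}\|F\|_p,
\end{equation}
and the same for $R_2$ alone.

\emph{Conditions {\rm (G1)} and {\rm (G2)}.} For $z\in\Dd(\eta')$ choose $s=\kappa\EE\langle G\rangle-\beta$, and put $Q=R_2(G)+\beta J$. Then
$$\Xi=Q+\kappa(\langle G\rangle-\EE\langle G\rangle)J.$$
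Suppose for the moment that $\omega\in\Dd(\eta)$. We claim that $\|Q\|_p\prec\lambda^{1/3}$.

If $N\le\lambda^{-1}$, we have $\|G-M(\omega)\|_2\prec\theta^{-C}\sqrt N$. So $R_2(G-M(\omega))$ has Hilbert--Schmidt norm $\prec\theta^{-C}\lambda^{1/2}$, and the claim follows from (G2). If $N>\lambda^{-1}$, then $Q$ and $\langle G\rangle$ fluctuate by $\prec\theta^{-C}\lambda^{1/2}$. Apply $R_2$ to $\EE G=M(\omega)(1+\EE\,\Xi G)$. By (G2) and \eqref{eq-interp},
$$\|\EE Q\|_p\prec\lambda^{1/3}+\theta^{-C}\lambda^{2/p}\bigl(\|\EE Q\|_p+n^{1/p}\lambda^{1/2}\bigr).$$
The term $\|\EE Q\|_p$ on the right can be absorbed, which proves the claim.

Consequently
\begin{equation}\label{eq-mean}
\|\Xi\|+\|\EE G-M(\omega)\|\prec\theta^{-C}N_*^{-1/2},\qquad|\EE\langle G\rangle-m|\prec N_*^{-1/4}.
\end{equation}
Conversely, $\omega\in\Dd(\eta)$ holds whenever $|\EE\langle G\rangle-m|\le\frac12\im m$. It also holds for $\im z=\sqrt{\eta'}$, where $|s|\prec1$ by Lemma \ref{lem2}. By continuity in $z$, \eqref{eq-mean} holds on all of $\Dd(\eta')$. In particular $\|\EE L\|\prec1$.

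Now (G2) for $H'$ follows from $\theta\|TQT^*\|_p\prec\|Q\|_p$. The second part of (G1) follows from \eqref{eq-mean} and \eqref{eq-conc}. So does the first, because for every fixed vector $f$
\begin{equation}\label{eq-iso}
\langle f,K'f\rangle\prec\langle K^{1/2}f,LK^{1/2}f\rangle\prec\langle f,Kf\rangle.
\end{equation}

\emph{Condition {\rm (G3)}.} Let $N\ge\lambda^{-6}$ and $U=|R_a|^{1/2}$. As before, it suffices to bound $\theta\|\Gamma\|_p$. Since $\|L\|\prec\theta^{-1}$ and $\|\EE L\|\prec1$, we have $\theta\|\EE\Gamma\|_p\prec\lambda^2$.

In \eqref{eq-Gamma} write $S_2=R_2+S_2^0$. By \eqref{eq-interp}, the first part contributes $\prec\lambda^{2+2/p}$ to the supremum. For the second we use the operator Cauchy--Schwarz inequality
$$\|\Tr_1((F\otimes1)U^2)\|\le\|F\|_2\,\|\Tr_1U^4\|^{1/2}.$$
Here $F$ is $J$ multiplied on both sides by contractions. By \eqref{eq-basic}, this part contributes $\prec n^{2/p}N^{-1/2}\le n^{2/p}\lambda^3$. Thus
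$$\|\Gamma-\EE\Gamma\|_p^2\prec\theta^{-C}\lambda^4(\lambda^{2/p}+n^{2/p}\lambda)\prec\lambda^4.$$

\emph{Condition {\rm (G4)}.} We have to bound $\theta^2\langle R,(L\otimes\overline L\otimes L\otimes\overline L)R\rangle$. Expand each $L$ into resolvents. By \eqref{eq-conc} it suffices to treat expectations. Use \eqref{eq-ibp}, or its conjugate, to replace one resolvent after another by the bounded matrix $M_j$. The terms containing $\Xi$, $S_1$ or $R_2$ have operator norm $\prec\theta^{-C}N_*^{-1/2}\le1$.

The only other terms contain $S_2^0=\frac\kappa N|J\rangle\langle J|$. They contract a plain and a conjugate leg of $R$ against a matrix, so their contribution is $\prec\theta^{-C}\max_a\|R_a\|\,\|R\|_2$. For $N\ge\lambda^{-6}$ this gives the bound
$$\theta^2\|R\|_2^2+\theta^{-C}\lambda^2\|R\|_2\prec(\theta N\lambda^7+\lambda)^2.$$

For $N<\lambda^{-6}$, bound $\overline L$ by $\theta^{-1}$ on both conjugate legs. Between the two plain legs no term $S_2^0$ occurs. We obtain the bound $\|R\|_2^2\prec\lambda^2$, as required.
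\end{proof}

Hence all scales $\theta^j\eta_1\ge\eta_*$ are good. Since $b$ may be arbitrarily small and $D$ arbitrarily large, part (i) of the theorem follows from Lemma \ref{lem1}, (G1) and a union bound over $O(n)$ energies.

For part (ii), fix $k$, take $D>k+1$, and let $\eta=\eta_*$. For $\phi_1,\ldots,\phi_k\in C_c^\infty(\mathbb R)$ put
$$\mathcal F(H^\sharp)=\prod_{j=1}^k\Tr\phi_j(n(H^\sharp-E)).$$
The limits of the expectations of such products determine the left side of \eqref{eq-sine}. Let $G^\sharp(z)=K^{-1/2}(H^\sharp-z)^{-1}K^{-1/2}$. By the Helffer--Sj\"ostrand formula, each factor is the integral of $\langle G^\sharp(E+\zeta/n)\rangle$ against a compactly supported complex measure which integrates every power of $|\im\zeta|^{-1}$. Lemma \ref{lem2} gives $\|G^\sharp\|\prec N_*/|\im\zeta|$.

First remove $V$ from \eqref{eq-lin}. This changes $\EE\mathcal F(H')$ by $\prec N_*^{k+1}\sqrt\eta$. Then interpolate by
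$$\Yy=\sqrt t\,Y+\sqrt{1-t}\,Z+(1-t)\beta J-\tfrac E2J,\qquad0\le t\le1.$$
After Gaussian integration by parts, the derivative of $\EE\mathcal F$ in $t$ consists of terms of two kinds. In the first kind, two factors are replaced by $N^{-2}$ times the contraction of $R$ with two matrices $G^\sharp JG^\sharp$. Here we use $\|R\|_2\prec\lambda$. In the second kind, one factor is replaced by
$$N^{-1}\Tr\bigl[G^\sharp JG^\sharp\,(R_2(G^\sharp)+\beta J)\bigr].$$
By (G2) and the resolvent identity between $G^\sharp$ and $M(E+i\eta)$, the last matrix has norm $\prec\lambda^{1/3}+\lambda\sqrt{N_*}\|G^\sharp\|$. The total change is therefore $\prec N_*^{k+3}\lambda^{1/3}$, which tends to zero if $b$ is small. The exceptional event contributes $O(n^{k-D})$. We have shown that, with the expectation now also over $H$,
\begin{equation}\label{eq-compare}
\EE\,\mathcal F(H)=\EE\,\mathcal F\bigl(H+\sqrt{\kappa\eta_*}\,W+\eta_*(\beta-E/2)\bigr)+o(1).
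\end{equation}

It remains to apply \cite[Theorem 2.2]{LSY}, in the Hermitian version recorded in the remark following it. It says the following. Let $H_0$ be deterministic, of polynomially bounded norm, and let $m_0(z)=\frac1n\Tr(H_0-z)^{-1}$. Suppose that
$$c\le\im m_0(x+iy)\le C\qquad\text{for }|x-E|\le\ell,\quad y_0\le y\le10,$$
where $n^{\delta-1}\le y_0\le n^{-\delta}$ and $\ell\le n^{-\delta}$ for some $\delta>0$. Let $n^\delta y_0\le t\le n^{-\delta}\ell^2$. Then at any energy within $\ell/2$ of $E$, the correlation functions of $H_0+\sqrt tW$ have the GUE limit. The rescaling is by the density of the measure whose Stieltjes transform is the unique solution of $m_t(z)=m_0(z+tm_t(z))$ in the upper half plane.

By part (i), with probability at least $1-n^{-D}$ this applies to $H_0=H$, with $y_0=n^{-1+b/2}$, $\ell=n^{-1/10}$ and $t=\kappa\eta_*$. For $|z-E|\le C\eta_*$ and $\im z>0$, part (i) also shows that $s\mapsto m_0(z+ts)$ maps a disc of radius $o(1)$ around $m$ into itself. So $m_t(z)=m+o(1)$, and the density in question is $\rho(E)+o(1)$. Together with \eqref{eq-compare}, this proves \eqref{eq-sine}. \qed

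\section{Examples}\label{examples}

\subsection{Ramanujan graphs}
Let $q$ and $\ell$ be distinct primes congruent to $1$ modulo $4$, with $q$ a square modulo $\ell$. Lubotzky, Phillips and Sarnak \cite{LPS} constructed a $(q+1)$-regular Cayley graph of $\mathrm{PSL}_2(\mathbb F_\ell)$. Its girth is at least $2\log_q\ell$, and its nontrivial eigenvalues have modulus at most $2\sqrt q$. Theorem \ref{theo1} applies for fixed $q$ and $\ell\to\infty$. Cubic examples are given in \cite{Mo}.

Without the phases, every nontrivial eigenvalue of the graph in \cite{LPS} has multiplicity at least $(\ell-1)/2$, so the level repulsion is due entirely to the disorder. After a gauge transformation the phases vanish on a spanning tree. On a cubic graph, $n/2+1$ independent random variables thus suffice to produce \eqref{eq-sine}.

\subsection{Condition (C2)}
The disjoint union of two copies of one of these graphs satisfies (C1), but has $d$ as a double eigenvalue. Its local statistics are a superposition of two independent sine processes. A bipartite graph has the eigenvalue $-d$. In that case the spectrum of $H$ is symmetric for every choice of phases, and \eqref{eq-sine} fails at $E=0$. So neither side of (C2) can be omitted.

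\subsection{A deterministic family}
Assign rationally independent numbers $a_e$ to the edges, for instance the square roots of distinct primes, and put $\varphi_e=ta_e$. This describes a fixed graph in a magnetic field whose strength $t$ is the only parameter. By Weyl's equidistribution theorem, averages over $t\in[0,t_0]$ converge, as $t_0\to\infty$, to the expectation over independent uniform phases. Hence \eqref{eq-sine} holds for this family, with $\EE$ replaced by the mean over the field strength.

\section{Delocalization}

The same induction controls the eigenvectors in any fixed direction.

\begin{theo}\label{theo2}
Under the hypotheses of Theorem \ref{theo1}, let $f$ be a deterministic unit vector and let $\varepsilon,D>0$. For large $n$ and with probability at least $1-n^{-D}$, every normalized eigenvector $\xi$ of $H$ with eigenvalue in $I$ satisfies
$$|\langle f,\xi\rangle|^2\le n^{-1+\varepsilon}.$$
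\end{theo}

\begin{proof}
At the scale $\eta_1$ we have trivially $\langle f,Kf\rangle\le\eta_1^{-1}\le n^{c_0}$. By \eqref{eq-iso}, the bound $\langle f,Kf\rangle\prec n^{c_0}$ persists down to the scale $\eta_*$. An eigenvector with eigenvalue within $\eta_*$ of $E$ therefore satisfies
$$|\langle f,\xi\rangle|^2\le2\eta_*\langle f,Kf\rangle\prec n^{-1+b+c_0}.$$
Choose $b+c_0<\varepsilon$, and take a union bound over $O(n)$ energies with $D$ increased accordingly.
\end{proof}

\end{document}
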